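\documentclass[11pt]{article}

\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{teo}{\bf Theorem}
\newtheorem{lema}{\bf Lemma}[section]
\newtheorem{cor}[lema]{\bf Corollary}
\newtheorem{propo}[lema]{\bf Proposition}
\newtheorem{defi}[lema]{\bf Definition}
\newtheorem{prob}{\bf Problem}
\theoremstyle{definition}
\newtheorem{remas}[lema]{\bf Remarks}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\diff}{\mathrm{Diff}}
\renewcommand{\phi}{\varphi}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{The smooth closing lemma fails on every surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
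\maketitle

\begin{abstract}
We build a smooth diffeomorphism of the disc and an open set which, for every perturbation that is small in some
$C^r$-topology, contains a recurrent point and no periodic point. Hence the $C^\infty$-closing lemma and the
$C^\infty$-general density theorem are false on the sphere, on every manifold of dimension at least two and, for
flows, on every manifold of dimension at least three.
\end{abstract}

\section{Recurrence that cannot be closed}

The $C^r$-closing lemma asks whether a recurrent point of a diffeomorphism can be made periodic by a $C^r$-small
perturbation. The question goes back to Poincar\'e and is the tenth problem in Smale's list~\cite{S}. Pugh~\cite{Pu}
answered it positively for $r=1$. He deduced the general density theorem: for a $C^1$-generic diffeomorphism, the
periodic points are dense in the non-wandering set.

In higher topologies, each of the known positive results uses some additional structure: the order of the
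interval~\cite{Y}, non-zero Lyapunov exponents~\cite{K}, a one-dimensional center bundle~\cite{GS}, or an invariant
area form~\cite{AI,CPZ,EH}. For strongly dissipative diffeomorphisms of the disc, Crovisier and Pujals~\cite{CP} used
the stable manifolds to recover a one-dimensional order, and proved that the periodic points accumulate on the support
of any invariant measure. They pointed out that the case of general surface diffeomorphisms was open.

The negative results restrict the perturbations. Gutierrez~\cite{Gu} built a flow on the torus whose recurrence cannot
be closed by $C^2$-small \emph{local} perturbations. Herman~\cite{H} found Hamiltonian flows, for some non-exact
symplectic forms on tori, which cannot be closed by smooth \emph{Hamiltonian} perturbations. We refer to~\cite{I} for
a recent survey.

We show that the closing lemma fails for unrestricted perturbations, and that this already happens in the disc $\DD$.

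\begin{teo}\label{t.main}
There exist an integer $r$, a $C^\infty$-diffeomorphism $f$ of $\DD$ equal to the identity near the boundary, and an
open set $U\subset\DD$ such that, for any diffeomorphism $g$ that is $C^r$-close to $f$,
\begin{itemize}
\item[--] $U$ contains a recurrent point of $g$,
\item[--] $U$ contains no periodic point of $g$.
\end{itemize}
\end{teo}

Since the example is local, it can be inserted in any manifold.

\begin{cor}\label{c.all}
Let $M$ be a closed manifold with $\dim M\geq 2$ and let $r\leq k\leq\infty$. There is a non-empty open subset of
$\diff^k(M)$ in which every diffeomorphism has a recurrent point that cannot be closed by a $C^k$-small perturbation,
and that is not in the closure of the periodic points. If $\dim M\geq 3$, the same holds for $C^k$ vector fields.
\end{cor}

The dimension two is optimal for diffeomorphisms, since the closing lemma holds on the circle. Our example neither
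preserves nor contracts the area, in accordance with~\cite{AI,CP}. We have not estimated $r$, and the proof gives a
large value. This leaves the following question.

\begin{prob}
Does the $C^2$-closing lemma hold for surface diffeomorphisms?
\end{prob}

The proof has two parts. The first one (theorem~\ref{t.self}) gives a finite system of planar maps which reproduces
itself at a smaller scale, in such a way that any perturbation is divided by two in the copy. Every perturbation of
this system thus contains a tower of copies which are more and more accurate.

This alone does not exclude periodic points: the orbits which fall between the domains of the maps are not controlled,
and may come back. In the second part, the accurate copies are used to process thin strips which cross $U$ from bottom
to top. Each strip is sent through $U$ many times, deformed in such a way that the effects of the perturbation average
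out along its whole length. The points with an uncontrolled future and the points with an uncontrolled past then lie in
parallel strips which do not meet. So each point of $U$ has a controlled half-orbit, and we check that it is not
periodic.

Several ideas come from other subjects. Correcting errors through self-simulation is the method of G\'acs~\cite{Ga} for
cellular automata and of Durand, Romashchenko and Shen~\cite{DRS} for tilings. The encoding of a tape in the digits of
a point of the plane is due to Moore~\cite{Mo} (see also~\cite{CMPP}), and we use Bennett's reversible
computations~\cite{Be}. Words in which systematic errors cancel to first order are used in quantum control~\cite{KV}.
Lemma~\ref{l.rigid} is a rigidity statement in the spirit of Weil~\cite{W}, lemma~\ref{l.prouhet} is Prouhet's
construction~\cite{Wr}, and lemma~\ref{l.dense} follows the Anders\'en--Lempert method, as in~\cite{FR}. Diffeomorphisms
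with a prescribed renormalization are built in~\cite{BGH}; here the renormalization also has to be insensitive to
perturbations.

\section{Circuits}\label{s.circuits}

We fix a large power $\Lambda$ of $4$, chosen in section~\ref{ss.graph}, and set $\eta=2^{-n}$, where $n$ is a large
integer. The \emph{gates} are the following maps and their inverses:
$$T(x,y)=(x+1,y),\quad D(x,y)=(x/2,y),\quad A(x,y)=((1-\eta)x,y),$$
$$S(x,y)=(x,y+x^2),\quad J(x,y)=\big(\tfrac{x}{1-x},y\big),\quad B(x,y)=(x+y,y),\quad \rho(x,y)=(-y,x),$$
$$p_\pm(x,y)=(\pm1+x/\Lambda,\,y).$$
Each gate is restricted to a \emph{rectangle}. This is $[-\frac12,\frac12]\times[-3,3]$ for $J^{\pm1}$, it is
$p_\pm([-3,3]^2)$ for $p_\pm^{-1}$, and it is $[-3,3]^2$ in the other cases.

\begin{defi}
A \emph{node} is one of the following:
\begin{itemize}
\item[--] a single gate, with one input and one output,
\item[--] a \emph{merge}, with two inputs that are sent by $p_+$ and $p_-$ to one output,
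\item[--] a \emph{fork}, with one input that is sent by $p_+^{-1}$ and $p_-^{-1}$ to two outputs.
\end{itemize}
Inputs and outputs are called \emph{ends}. A \emph{circuit} is a finite set of nodes, with a pairing of some outputs
with some inputs. Each pair, and each free end, carries a copy of the disc of radius $20$, called a \emph{sheet}.
\end{defi}

The gates of a circuit preserve the orientation, and have disjoint rectangles and disjoint images. If the sheets are
embedded as disjoint discs in $\DD$, the circuit thus extends to a diffeomorphism of $\DD$, isotopic to the identity
relative to a neighborhood of the boundary. A \emph{perturbation} replaces each gate $a$ by $a\circ(\id+e_a)$. The
vector field $e_a$ is the \emph{error} of $a$, and the \emph{size} of the perturbation is $\|e\|=\max_a\|e_a\|_{C^r}$.

For a word $w=a_k\cdots a_1$, with \emph{partial compositions} $\phi_i=a_{i-1}\circ\dots\circ a_1$, we define the
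(first order) error
$$e(w)=\sum_i\phi_i^*e_{a_i},\qquad\text{where }\phi^*X=(D\phi)^{-1}\,X\circ\phi.$$
It satisfies $e(w_2w_1)=e(w_1)+w_1^*e(w_2)$.

\begin{lema}\label{l.comp}
Consider a word $w$ in smooth local diffeomorphisms, and a compact rectangle whose successive images lie in the
interior of their domains. On this rectangle the perturbed word has the form $w\circ(\id+e(w)+e')$, with
$$\|e'\|_{C^r}\leq C_r\,\|e\|\sum_i\|(D\phi_i)^{-1}\|\,\|D\phi_i\|^r+O(\|e\|^2),$$
where $C_r$ only depends on $r$.
\end{lema}
\begin{proof}
The perturbed word is the composition of $w$ with the maps $\phi_i^{-1}\circ(\id+e_{a_i})\circ\phi_i$, which are equal
to $\id+\phi_i^*e_{a_i}+O(\|e\|^2)$ in the $C^r$-norm. When one composes them, each field $\phi_i^*e_{a_i}$ is evaluated
at a point which has moved by $O(\|e\|)$. In its derivatives up to order $r$, this changes every term by $O(\|e\|^2)$,
except the one which contains $D^re_{a_i}$. That term is bounded as stated.
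\end{proof}

\paragraph{Memory.}
For a string $u\in\{\pm1\}^\ell$ we set $[u]=\sum u_i\Lambda^{1-i}$. We say that the point $(0,[u])+z$ has
\emph{memory} $u$ and \emph{data} $z$; the second coordinate of $z$ will be smaller than $3\Lambda^{-\ell}$. A fork
conjugated by $\rho$ removes the first bit of $u$, and a merge conjugated by $\rho$ adds a bit. With a fork and a merge
one can also move a bit from the coordinate $y$ to the coordinate $x$, or back.

Any permutation of $\{\pm1\}^k$ can be applied to the first $k$ bits by a circuit with $O(2^k)$ nodes, called its
\emph{table}. It consists of $\rho^{-1}$, a tree of forks, a tree of merges and $\rho$, the leaves of the two trees
being paired according to the permutation. A table does not change the data. Moving bits to $x$ and exchanging adjacent
bits, one can apply it to any $k$ of the $\ell$ bits, at the cost of a number of nodes polynomial in $\ell$.
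\medskip

The following is the main step in the construction.

\begin{teo}[Self-correcting circuits]\label{t.self}
There exists $r\geq 2$ with the following property. Let $\cX$ be a circuit with four distinguished free ends: an
\emph{upper} and a \emph{lower} input, and an \emph{upper} and a \emph{lower} output. For $n$ large, $\cX$ is contained
in a circuit $\cC$ in which the lower ends are still free, and there is $C_0>0$ such that the following holds.

For any perturbation $g_0$ of $\cC$ of small size $\varepsilon$, there are perturbations $g_m$ of $\cC$, of size at most
$C_02^{-m}\varepsilon$, and embeddings $\Psi_m$ of the union of the sheets of $\cC$ into the union of the sheets that do
not belong to $\cX$, such that for each $m\geq0$:
\begin{itemize}
\item[--] on the rectangle of each gate, $\Psi_m\circ g_{m+1}=g_m^k\circ\Psi_m$ for some $k\geq1$;
\item[--] some iterates of $g_m$ lead from the upper output to the image by $\Psi_m$ of the lower input, and from the
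image by $\Psi_m$ of the lower output to the upper input. Read through $\Psi_m$, these two maps are defined on
$[-2,2]^2$ and are $C_02^{-m}\varepsilon$-close to the identity in the $C^2$-norm.
\end{itemize}
\end{teo}

The dynamics of $g_0$ thus contains disjoint copies of $\cX$, one at each \emph{level} $m\geq0$. Each copy is connected
in both directions to the next one.

\section{Words which cancel their errors}\label{s.words}

We fix a large integer $K$ and set $r=K+1$. In this section and the next one, $u\lesssim v$ means that $u\leq n^cv$ for
$n$ large, where $c$ may depend on $K$. The letter $C$ denotes various exponents \emph{which depend neither on $K$ nor
on $n$}. A \emph{fixed} object is one that does not depend on $n$. At the end, $K$ will be chosen larger than $C$.

The \emph{letters} are $T,D,A,S,B$, the map $J_\eta(x,y)=(x/(1-\eta x),y)$, and their inverses. They are not restricted
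to rectangles here. We take two copies of the letters, at two \emph{sites} $0$ and $1$. We add a letter $V$ which goes
from $0$ to $1$ and a letter $V^{-1}$ which goes from $1$ to $0$; both act as the identity of the plane. Each letter has
its own error. A \emph{loop} is a word from a site to itself which acts as the identity.

A pair $h=(h_0,h_1)$ of vector fields defines errors $\delta h$, by $\delta h(w)=w^*h_j-h_i$ for a word $w$ from $i$ to
$j$. They correspond to changes of coordinates, and vanish on loops.

A word, depending on $n$, is \emph{tame} if its length is $\lesssim1$ and if, on any fixed ball and for any fixed $j$,
its partial compositions satisfy
$$\|\phi\|_{C^j}\lesssim1,\qquad \|D\log\det D\phi\|_{C^j}\lesssim1,\qquad 1/\det D\phi\lesssim\eta^{-C}.$$
The operators $\phi^*$ then multiply the $C^r$-norms by a factor $\lesssim\eta^{-C}$.

\begin{propo}\label{p.words}
For any fixed word $\gamma$, there is a tame word $\widehat\gamma$, made of a loop followed by $\gamma$, such that for
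any family $e$ of errors that are polynomial of degree at most $K$, the $K$-jet at the origin satisfies
$$\big|j^K_0\big(e(\widehat\gamma)-\delta h(\gamma)\big)\big|\lesssim\eta^K|e|.$$
Here $h_i$ is a polynomial field, given by a fixed linear function of the errors at the site $i$; this function depends
neither on $i$ nor on $\gamma$. If $B^{\pm1}$ are the only letters at the site $i$ with non-zero error, then
$h_i\in\RR\,\partial_y$. When $\gamma=V$, the loop may be put after $\gamma$ instead.
\end{propo}

We first show that loops detect all the errors, up to a change of coordinates. We then convert what they detect into an
arbitrary correction.

\subsection{Rigidity}

Let $G$ be the group generated by $T,D,S,B$. The commutator of $S$ and $T$ is $(x,y+2x-1)$. Conjugating it by $T$ and
$D$, one sees that $G$ contains all the affine maps whose coefficients are dyadic and whose determinant is a power of
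$2$. We fix words for $T'=(x,y+1)$, $D'=(x,y/2)$, $R=-\id$, $H=\frac12\id$ and $\rho$.

\begin{lema}\label{l.rigid}
There exist a map $e\mapsto h$ as in proposition~\ref{p.words}, a fixed degree $d$, and a fixed number of tame loops at
the site $0$, called \emph{relations}, with the following properties, in any fixed $C^j$-norm on any fixed ball.
\begin{itemize}
\item[--] The error of each relation is a polynomial field of degree at most $d$, up to $O(\eta^{K+3}|e|)$.
\item[--] If $\ell_\beta(e)$ denote the coefficients of these polynomials and $\epsilon=\max_\beta|\ell_\beta(e)|$, then
on each letter $\|e-\delta h\|\lesssim\epsilon+\eta^{K+3}|e|$.
\end{itemize}
\end{lema}
\begin{proof}
Consider first the letters of $G$ at one site. Suppose that $e$ vanishes on all the loops in these letters, so that it
is a cocycle on $G$. We claim that $e=\delta h$ for a unique polynomial field $h$.

The difference equations $(T^*-1)h=e(T)$ and $(T'^*-1)h=e(T')$ are compatible, hence have a polynomial solution. So we
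may assume that $e$ vanishes on $\ZZ^2$. For an affine $g\in G$, the field $e(g)$ is then invariant by a lattice of
translations, hence is constant. It follows that $e$ vanishes on all the dyadic translations. Since $Rg$ and $gR$ differ
by a translation, we get $2e(g)=e(R)-g^*e(R)$. After changing $h$ by a constant field, $e$ vanishes on all the affine
maps of $G$. As $S$ conjugates translations to affine maps, $e(S)$ is constant. As $S$ commutes with $(x/2,y/4)$, it is
zero. The field $h$ is unique because no non-zero field is $G$-invariant. This proves the claim.

If moreover only $B^{\pm1}$ have errors, then $h$ is invariant by $T,D,S$, so that $h\in\RR\,\partial_y$. We extend
$e\mapsto h$ linearly to all the families of errors, keeping this last property. The space of errors is
finite-dimensional, so finitely many fixed loops are enough to get $e-\delta h=O(\epsilon)$ on the letters of $G$.

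We now replace $e$ by $e-\delta h$, and add the relations $a^{-1}a$ for all the letters $a$. The map $A$ commutes with
$D$, $D'$ and $T'$. These relations give $e_A=\alpha\,x\partial_x+O(\epsilon)$. The word $T_1=TAT^{-1}A^{-1}$ is the
translation by $(\eta,0)$, so $T^{-1}D^{-n}T_1D^n$ is a tame loop. Its error is $-(1-\eta)\eta^{-1}\alpha\,\partial_x$,
up to a term $\lesssim\eta^{-1}\epsilon$. Hence $|\alpha|\lesssim\epsilon$.

For $J_\eta$ we use the relations
$$J_\eta T'=T'J_\eta,\qquad J_\eta T=A^{-1}TJ_\eta A^{-1},\qquad DJ_\eta=J_\eta^2D.$$
Expanding in powers of $\eta$, all the fields which appear are polynomials of fixed degree, up to $O(\eta^{K+3}|e|)$. As
$\eta\to0$, the linear map which sends $e_{J_\eta}$ to the errors of these relations tends to
$(T'^*-1,\;T^*-1,\;2D^*-1)$. This limit is injective on polynomial fields, which gives the estimate for $J_\eta$.

Finally $V$ commutes with $T$, $T'$ and $R$, which gives the estimate for $V$. The relations of the site $1$ are brought
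to the site $0$ by conjugating with $V$; this adds $e(V^{-1}V)$ to their errors.
\end{proof}

\subsection{Proof of proposition~\ref{p.words}}

A \emph{switch} is a pair $L_\pm$ of tame loops at the site $0$. We write $e(L_\pm)=Y\pm X$ and call $X$ the
\emph{signal} and $Y$ the \emph{cost}. We require that, for arbitrary smooth errors, any fixed norm of $Y$ is
$\lesssim\eta^{-1}$ times some fixed norm of the errors. A relation and the empty word form a switch.

Concatenating switches adds their signals, and exchanging $L_+$ with $L_-$ changes the sign. Conjugating both loops by a
fixed word $g$ replaces $X$ by $g^*X$; the error of $g^{-1}g$ goes into the cost. So we may apply to the signals any
fixed integer combination of the operators $g^*$.

\paragraph{\it Extracting a coefficient.}
On polynomial fields of degree at most $d$, the partial derivatives are rational polynomials in $T^*$ and $T'^*$. The
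projection on the constant fields is a rational polynomial in $H^*$. The linear maps of $G$ span all the matrices. Hence
for each $\beta$ there is a switch whose signal is a fixed non-zero multiple of $\ell_\beta(e)\,\partial_x$, up to
$O(\eta^{K+3}|e|)$.

\paragraph{\it Changing its size.}
For $0\leq i\leq 3n$ we set $Z=H^i$ and consider the loops
$$(Z^{-1}L_\pm Z)\,(R^{-1}Z^{-1}L_\mp ZR).$$
They are tame, and a constant signal is multiplied by $2^{i+1}$. The new cost is
$$(1+R^*)\big(Z^*Y+e(Z^{-1}Z)\big)+e(R^{-1}R).$$
For any field $W$, the fields $(1+R^*)(H^k)^*W(z)=2^k\big(W(2^{-k}z)-W(-2^{-k}z)\big)$ are bounded uniformly in $k$ in
terms of the derivatives of $W$. So we have a switch again. In the other direction, the operator $1-(A^{-1})^*$
multiplies $\partial_x$ by $\eta$. We apply it at most $K+2$ times.

\paragraph{\it Changing its shape.}
The $\QQ$-span of the fields $g^*\partial_x$, $g\in G$, is invariant by $\log S^*=[x^2\partial_y,\cdot\,]$. In terms of
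Hamiltonians this operator sends $y^k$ to a non-zero multiple of $x^2y^{k-1}$, and $SL_2(\ZZ)$ acts irreducibly on the
homogeneous polynomials of each degree. So this span contains all the divergence-free fields with rational polynomial
coefficients. If $W=(W_1,W_2)$ is such a field, then
$$(J_\eta^*-1)W=\eta\,[x^2\partial_x,W]+O(\eta^2),\qquad \operatorname{div}[x^2\partial_x,W]=-2W_1,$$
and $W_1$ is arbitrary.

Together, these operations give a fixed basis $(b_k)$ of the space of $K$-jets with the following property. For any
$\beta$, any $k$, and any power $s$ of $2$ in $[\eta^{K+2},\eta^{-2}]$, there is a switch whose signal has $K$-jet
$$\ell_\beta(e)\,s\,(b_k+o(1))+O(\eta^K|e|).$$
The vector $o(1)$ does not depend on $e$ and tends to $0$ as $n\to\infty$, uniformly in $s$.

\paragraph{\it Choosing the signs.}
Let $\widehat\gamma$ consist of four copies of each of these switches, with signs to be chosen, followed by $\gamma$. It
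is tame. Let $Y$ be the total cost, which does not depend on the signs. The field $Y+e(\gamma)-\delta h(\gamma)$ only
depends on $e-\delta h$. By lemma~\ref{l.rigid} its $K$-jet is $\lesssim\eta^{-1}(\epsilon+\eta^{K+3}|e|)$. By duality,
this jet can be written as $\sum_\beta\ell_\beta(e)\,v_\beta$ up to a term $\lesssim\eta^K|e|$, where the vectors
$v_\beta$ do not depend on $e$ and satisfy $|v_\beta|\lesssim\eta^{-1}$.

For each $\beta$ we choose the signs by decreasing values of $s$. If the coordinates of what remains of $v_\beta$ are
bounded by $4s$, then the switches of size $s$ can reduce them below $(1+o(1))s\leq 2s$. At the end they are bounded by
$2\eta^{K+2}$. Since $|\ell_\beta(e)|\lesssim\eta^{-1}|e|$, this gives the estimate. When $\gamma=V$, the same
construction can be done at the site $1$.\qed

\subsection{Tags}

In a circuit, two uses of the same gate must happen at different points, so their errors are not exactly equal. We
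distinguish them by strings, called \emph{tags}, whose effect cancels.

\begin{lema}\label{l.prouhet}
For any $L\lesssim1$, there are $N\lesssim1$ and $2L$ disjoint sets of strings of a same length $O(\log n)$, called
\emph{classes}, half of cardinal $N$ and half of cardinal $N-1$, such that for any polynomial $Q$ of degree at most $K$,
the sum of $Q([t])$ over a class only depends on its cardinal.
\end{lema}
\begin{proof}
Encode $(a_0,\dots,a_K)\in(\ZZ/L)^{K+1}$ by $K+1$ blocks of bits, and sort these strings according to $\sum a_i$. The
function $Q([t])$ is a sum of terms which each omit one block, so its sum is the same on each of the $L$ sets. Do the
same with $L+1$, and keep $L$ of the sets. Choose positive integers $a,b\lesssim1$ with $a(L+1)^K-bL^K=1$. The classes are
unions of $a$ copies of a set of the second kind, or of $b$ copies of a set of the first kind, the copies being
distinguished by a prefix.
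\end{proof}

Consider finitely many fixed words $\gamma$. Let $\check\gamma$ be the word which proposition~\ref{p.words} gives for
$\gamma^{-1}$, and
$$\gamma^\sharp=\widehat\gamma\,(\check\gamma\,\widehat\gamma)^{N-1}.$$
Each position in one of the words $\widehat\gamma$ (resp. $\check\gamma$) receives its own class of cardinal $N$ (resp.
$N-1$). The tags of this class are given to the successive occurrences of that position in $\gamma^\sharp$.

Given a number $\|e\|$, we use the following terms for the derivatives of order $j\leq r$ of a vector field.
\begin{itemize}
\item[--] A field $X(z,t)$ with a real parameter $t$ is \emph{slow} if its derivatives in $(z,t)$ are
$\lesssim\eta^{j-C}\|e\|$ for $|z|\lesssim1$ and $|t|\leq2$.
\item[--] A field $X(z)$ is \emph{negligible} if its derivatives are $\lesssim\eta^{K-j-C}\|e\|$ for $|z|\lesssim\eta$.
\end{itemize}

\begin{cor}\label{c.tags}
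Assume that $|\gamma(0)|\leq\eta$, and that an occurrence of a letter $a$ with tag $t$ has error $e_a(\cdot,[t])$, where
$e_a$ is slow. Then the error of $\gamma^\sharp$ is $\delta h(\gamma)$ plus a negligible field. The field $h_i$ is a
polynomial of fixed degree and of size $\lesssim\eta^{-C}\|e\|$, which only depends on the functions $e_a$ at the site
$i$. It belongs to $\RR\,\partial_y$ if these functions vanish for $a\neq B^{\pm1}$.
\end{cor}
\begin{proof}
By tameness, replacing each $e_a$ by its Taylor polynomial of degree $K$ makes a negligible change. All the copies of
$\widehat\gamma$ have the same partial compositions. Their total error is thus the error of one copy, where the error at
each position is summed over its class. By lemma~\ref{l.prouhet} this sum only depends on the letter, and
proposition~\ref{p.words} gives $\delta h'(\gamma)$ plus a negligible field. In the same way the copies of
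$\check\gamma$ contribute $\gamma^*\delta h''(\gamma^{-1})=-\delta h''(\gamma)$. We set $h=h'-h''$.
\end{proof}

The same proof applies if the error of a letter is a sum of two slow fields evaluated at two tags, provided that each
of these tags runs through a class of the right cardinal.

\section{Self-correction: proof of theorem~\ref{t.self}}\label{s.self}

A point of the copy is represented by a memory, which tells where it is in $\cC$, and by very small data, which give
its coordinates. Corollary~\ref{c.tags} is used twice. It first removes the errors of the gates which read the whole
memory. This requires additional gates, but these are almost insensitive to the last bits of the memory. A second
application, with tags stored in these last bits, removes their errors.

The memory has a constant length $\ell\leq Cn$, as will be checked in section~\ref{ss.describe}. We set
$\vartheta=\Lambda^{-\ell}$ and choose two scales $\sigma$ and $\lambda=\eta^2\sigma$, where $\sigma\leq\eta^2\vartheta^2$
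is a power of $\eta^2$ with an exponent independent of $K$ and $n$.

\subsection{Protected operations}\label{ss.protect}

A letter $a$ \emph{at scale} $s$ is the map $z\mapsto s\,a(z/s)$ on the data. Here $s$ is one of
$\sigma,\lambda,\eta^4\lambda$.

\paragraph{Blind circuits.}
The letters $D$ and $A$ are gates. The word
\begin{equation}\label{e.transl}
T_0=T,\qquad T_{j+1}=T_jAT_j^{-1}A^{-1}
\end{equation}
is the translation by $(\eta^{j+1},0)$, which gives $T$ at scale $s$. To get $S$ we multiply $x$ by $s^{-1/2}$, apply
the gate $S$, and multiply back. To get $J_\eta$ we do the same with the factor $\eta/s$ and the gate $J$.

These chains have $O(n)$ gates, which commute with the vertical translations. So they act correctly whatever the memory
is. In the variable $z/s$, the derivatives of order $j\geq1$ of their partial compositions are $\lesssim\eta^j$, and
their Jacobians are larger than $\eta^C$.

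\paragraph{Reading circuits.}
We will need a bounded number of permutations of the memory, made of tables. We also need $B$. To apply $\rho$ to the
data, multiply $x$ by $1/\vartheta$, move all the bits to $x$, apply the gate $\rho$, multiply $x$ by $\vartheta$, and
reverse the order of the bits. The shear $(x,y-x)=\rho^{-1}B\rho$ commutes with the vertical translations, so it acts
directly on the data. Conjugating it by the previous operation gives $B$.

An orbit crosses $\lesssim1$ gates in such a \emph{reading circuit}. These gates are affine. The linear parts of the
partial compositions and their inverses have norm at most $\vartheta^{-2}$. The action on the data, which is $B^{\pm1}$
or the identity, commutes with the horizontal translations.

The circuit $\cC$ contains \emph{one copy} of each reading circuit and of its inverse. It is preceded by a tree of
merges and followed by a tree of forks, so that it can be called from many places. A \emph{call} with tag $t$, of length
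$b$, multiplies $x$ by $\eta\Lambda^b/\sigma$, enters the tree of merges at the leaf $t$, and multiplies $x$ by
$\sigma/\eta$. This adds $(\sigma/\eta)[t]$ to $x$. After the reading circuit these steps are reversed, and the orbit
leaves the tree of forks by the leaf $t$. This works for all data $\lesssim\sigma$. For a given memory, the error of the
reading circuit itself is a slow function of $(z/\sigma,[t])$.

\paragraph{Protection.}
Let $\gamma$ be $B^{\pm1}$, or a permutation of the memory. In the second case we see it as the letter $V$, the two
sites being the memories $u$ and $u'$ before and after. The \emph{protected} version of $\gamma$ follows the word
$\gamma^\sharp$ at scale $\sigma$. It uses a call for each occurrence of $B^{\pm1}$ or $V^{\pm1}$, and a new blind
circuit for each other occurrence. There will be a bounded number of protected circuits, and we give them disjoint
classes of tags from one application of lemma~\ref{l.prouhet}.

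We apply corollary~\ref{c.tags} to the errors of the reading circuits alone. Their contribution to the error of a
protected circuit is
\begin{equation}\label{e.read}
\gamma^*\big(c(u')\,\partial_y\big)-c(u)\,\partial_y+\text{a field which is negligible at scale }\sigma.
\end{equation}
The number $c(u)$ satisfies $|c(u)|\lesssim\eta^{-C}\|e\|$, and is the same for all the protected circuits. At every
other gate of a protected circuit, the orbit is at a point $(0,[u])+\psi(z)$ or $(0,[u'])+\psi(z)$, where neither the
gate nor the map $\psi$ depends on the memory.

\subsection{Decomposition of the nodes}\label{ss.graph}

A point $\zeta$ of a sheet of the copy is represented by the data $\eta^2\lambda\zeta$. The \emph{moves} are the fixed
words $T_2,D,A,S,J_\eta,B,\rho$ and their inverses, at scale $\lambda$. On $\zeta$, the move $T_2$ acts as $T$, and the
linear moves act as themselves. The gate $S$ is the sequence of moves $D^nSD^{-n}$, and the gate $J$ is the move
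$J_\eta$ repeated $\eta^{-3}$ times. This also gives all the elements of $G$, in particular $p_\pm$.

Before testing in which rectangle of a fork a point lies, we shrink the two rectangles. Let
$$S_1=\big(x,\,y+\tfrac12(x^2-1)\big),\qquad S_2=\big(x-\tfrac12(y^2-1),\,y\big),$$
and let $\Pi\in G$ be the linear map which fixes $(1,1)$ and divides $(1,-1)$ by a large power of $2$. The map
$\Pi S_2S_1\Pi$ fixes the points $\pm(1,1)$. At both of them its derivative is close to one half of the orthogonal
projection on the diagonal. After a conjugacy by a similarity, we get $P\in G$ which fixes $(\pm1,0)$ and satisfies
$\|DP\|<3/4$ near these points. We now choose $\Lambda$ so large that
$$Q=P^{8n}\circ(x,y/\Lambda)$$
sends the rectangle of $p_\pm^{-1}$ within distance $O(\eta^3)$ of $(\pm1,0)$. All the derivatives of $Q$ are then
$O(\eta^3)$ there.

We replace each node of $\cC$ by a directed graph. A single gate becomes the path of its moves. A fork becomes the path
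of $Q$, followed by two edges, called \emph{splits} $\pm$, and by the paths of $p_\pm^{-1}Q^{-1}$. A merge becomes the
reversed graph, with two \emph{joins}. Paired ends are linked by one more edge, a \emph{connection}. Splits, joins and
connections do not act on $\zeta$.

Along the path of a gate, let $\phi$ send a point of its rectangle to the current data divided by $\lambda$. Then
\begin{equation}\label{e.frames}
\|\phi\|_{C^{r+1}}\lesssim\eta,\qquad\|D\log\det D\phi\|_{C^r}\lesssim1,\qquad1/\det D\phi\lesssim\eta^{-C}.
\end{equation}
At a split or a join, \eqref{e.frames} also holds for the coordinate of scale $\eta^4\lambda$ centered at
$z_\pm=(\pm\eta^2\lambda,0)$.

The \emph{name} of a vertex consists of a code for its node and of a \emph{local part}. The local part has $3n+O(1)$
bits; it gives the type of the node and the position of the vertex, and tells whether the vertex is a lower end of
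$\cX$. There are two permutations $\nu_\pm$ of the local parts such that each edge inside a node is followed by applying
one of them. The connections are followed by applying the involution $\kappa$ which exchanges the names of paired ends.

\subsection{The main cycle}

The memory contains, in this order: a flag bit, an instruction code, a name, a blank work space of at least $n$ bits,
and a tag. The \emph{instructions} are the following.
\begin{enumerate}
\item The letters at scale $\lambda$. We use a protected circuit for $B^{\pm1}$, and blind circuits otherwise.
\item The letters at scale $\eta^4\lambda$ centered at $z_+$ or at $z_-$. They are obtained in the same way,
conjugating by a translation~\eqref{e.transl}.
\item The protected permutations $\nu_\pm^{\pm1}$ and $\kappa$.
\item The \emph{test}. It multiplies $x$ by $1/(\eta^2\lambda)$ and applies a fork, so that the data near $z_+$ and near
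$z_-$ go to different outputs. On each output the data are restored, and on the output $-$ a protected involution $F$ of
the tags is applied. The two outputs are then merged by reversing the first steps.
\end{enumerate}

To each kind of edge we associate a word in the instructions. The two sites are the names of its two vertices, and $V$
is the instruction which changes the first name into the second. For a move $\gamma$ we take $(V\gamma)^\sharp$, and for
a connection we take $V^\sharp$.

For splits and joins we also apply proposition~\ref{p.words} to the letters centered at $z_\pm$. In that application the
two sites have the same name, and the test plays the role of both $V$ and $V^{-1}$. We get a word $O_\pm$ which begins
with the test, and a word $O'_\pm$ which ends with it. The word of the edge is $w(w'w)^{N-1}$, where
$$(w,w')=(\widehat VO_\pm,\;O'_\pm\check V)\ \text{ for a split},\qquad
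(w,w')=(O'_\pm\widehat V,\;\check VO_\pm)\ \text{ for a join}.$$

All these words receive tags from a second application of lemma~\ref{l.prouhet}. A tag thus determines a kind of edge,
an occurrence in its word, and an instruction. The involution $F$ exchanges the corresponding tags of the first
positions of $O_+$ and $O_-$, and those of the last positions of $O'_+$ and $O'_-$. It fixes the other tags. In this way
$O_\pm$ can be started with the tag of $O_+$, without knowing the sign, and $O'_\pm$ always finishes with the tag of
$O'_+$.

The \emph{main cycle} of $\cC$ does the following.
\begin{itemize}
\item[--] It writes the code of the instruction given by the tag (a protected permutation).
\item[--] It goes to this instruction by a tree of forks, executes it, and comes back by a tree of merges. The bits
which are read are put back during the execution.
\item[--] It erases the code (a protected permutation).
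\item[--] It replaces the tag by the next one (a protected permutation). At the end of the word of an edge, the next
tag is the \emph{initial tag} of the vertex reached: the first tag of the edge which leaves it, with the sign $+$ for a
split.
\item[--] It removes the flag by a fork and puts it back by a merge.
\end{itemize}
The fourth step only involves the flag, the local part and the tag. It is injective, since a vertex has only one
incoming edge, except for two joins, which finish with the same tag. So it extends to a permutation.

Each sheet $s$ has a name: that of its input end if there is one, and that of its output end otherwise. Let $u_s$ be the
memory made of this name and its initial tag. We set
$$\Psi(\zeta)=(0,[u_s])+\eta^2\lambda\,\zeta\qquad\text{for }\zeta\in s,$$
in the sheet where the main cycle starts.

The two lower ends are treated separately. The flag is raised only in their memories $u_s$; the fourth step raises and
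lowers it. In the last step, the two ends which correspond to a raised flag are not paired together. The one of the fork
is linked to the upper input of $\cX$, by a chain which removes the memory of the lower output and undoes the scaling.
The one of the merge is linked in the same way from the upper output. For the lower output, $\Psi$ takes its values in
the sheet just before this fork.

\subsection{The circuit contains its own description}\label{ss.describe}

It remains to build $\kappa$. It will contain four copies of the table of an involution $\theta$ of $\{\pm1\}^{4n}$. The
nodes of their trees are called \emph{special}, and all the other nodes of $\cC$ are \emph{ordinary}.

So far there are $\lesssim\eta^{-3}$ ordinary nodes, and we will add $\lesssim1$. So we can number their ends, and the
roots of the eight special trees, with $4n$ bits; the number of an end includes the code and the type of its node. A
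special node is coded by its tree and by its address in the tree. We let $\theta$ be the pairing of the numbered ends,
extended by the identity.

On a numbered end, $\kappa$ is given by $\theta$. Inside a special tree, it adds or removes one bit of the address. On a
leaf, it passes to the opposite tree and applies $\theta$ to the address. Thus $\kappa$ is computed by a Boolean network
with $O(n)$ gates and one evaluation of $\theta$. \emph{This network does not depend on the values of $\theta$}, so the
definition is not circular.

We make it reversible as in~\cite{Be}. Compute all the intermediate values in $O(n)$ blank bits, add the result to a
register modulo $2$, and undo the computation. This gives $(v,v')\mapsto(v,v'\oplus\kappa v)$ and uses $\theta$ twice.
Two such steps give
$$(v,0)\mapsto(v,\kappa v)\mapsto(v\oplus\kappa\kappa v,\kappa v)=(0,\kappa v),$$
and one exchanges the two registers. Each Boolean gate is a table on three bits. This completes $\cC$. The tags have
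length $O(\log n)$, so that $\ell\leq Cn$ for $n$ large.

\subsection{Contraction of the errors}

Let $a$ be a gate of $\cC$, from a sheet $s$ to a sheet $s'$. By construction, the image by $\Psi$ of its rectangle
follows a single word $W$ of $\lesssim\eta^{-3}$ gates outside $\cX$. It stays in the interior of their rectangles, and
$W\circ\Psi=\Psi\circ a$. As functions of $\zeta$, the partial compositions of $W$ satisfy
\begin{equation}\label{e.top}
\|D\phi\|\lesssim\eta,\qquad\|(D\phi)^{-1}\|\lesssim\eta^{-C}.
\end{equation}
Let $g$ be a perturbation, and let $\|e\|$ be its size outside $\cX$.

\begin{lema}\label{l.first}
There are polynomial fields $h_s$, of fixed degree and of size $O(\|e\|)$, such that for any gate $a$ outside $\cX$,
$$\big\|\Psi^*e(W)-(a^*h_{s'}-h_s)\big\|_{C^r}\lesssim\eta^{K-C}\|e\|.$$
\end{lema}
\begin{proof}
We start with the gates of the reading circuits, which contribute the terms~\eqref{e.read}. Between two protected
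circuits the memory is restored, and the data undergo a map which commutes with the vertical translations. So the terms
$c(u)\partial_y$ telescope, and leave one term for $s$ and one for $s'$. The negligible fields are pulled back by maps
which satisfy~\eqref{e.frames} at scale $\sigma$. Each of them then has $C^r$-norm $\lesssim\eta^{K-C}\|e\|$, and there
are $\lesssim\eta^{-3}$ of them.

We now consider all the other gates. In the last two steps of the main cycle, some of them are crossed with the new tag
in the memory. We count these with the next instruction. For the whole word $W$, this adds one slow field attached to
$s$ and removes one attached to $s'$. Their Taylor polynomials are included in $h_s$ and $h_{s'}$.

Fix an edge. With this convention, the gates counted with an instruction, and the maps $\psi$ which give the position of
the data there, only depend on the instruction. The tag $t$ only shifts the orbit by a multiple of $[t]$ smaller than
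$\eta$, up to a constant factor, since it comes after the work space. So for a given name, the error of an instruction
is a slow function of $[t]$ and of the data. The data are measured at scale $\lambda$ for the instructions 1 and 3, and
at scale $\eta^4\lambda$ around $z_\pm$ for the instructions 2 and 4. For the test there are two slow terms, evaluated at
$t$ and at $F(t)$.

Corollary~\ref{c.tags} applies. The words $O_\pm$ and $O'_\pm$ act as the identity and their two sites have the same
errors, so their total contribution is negligible. The other words contribute $\delta h$ plus a negligible field, and
$h$ only depends on the name. The terms $\delta h$ telescope along the path of $a$. By~\eqref{e.frames}, the negligible
fields contribute $\lesssim\eta^{K-C}\|e\|$.
\end{proof}

\paragraph{\it End of the proof of theorem~\ref{t.self}.}
We set $\Psi_g=\Psi\circ(\id+h_s)$ on the sheet $s$. It is an embedding if $\|e\|$ is small. We define a perturbation
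$g'$ of $\cC$ by replacing each gate $a$ with the perturbed word $W$, read through $\Psi_g$. Its first order error is
$\Psi^*e(W)+h_s-a^*h_{s'}$. By lemmas~\ref{l.comp} and~\ref{l.first} and by~\eqref{e.top}, the size of $g'$ outside
$\cX$ is at most
$$n^c\,\eta^{K-C}\,\|e\|+O(\|e\|^2).$$
We fix $K>C$, and then $n$ large. For $\|e\|$ small, this is at most $\|e\|/2$. The size of $g'$ on $\cX$ is $O(\|e\|)$,
by lemma~\ref{l.comp}. We set $g_{m+1}=g_m'$ and $\Psi_m=\Psi_{g_m}$. The second item of the theorem follows from
lemma~\ref{l.comp}, applied to the two chains which link the main cycle with $\cX$.\qed

\section{Prescribing circuits at deep levels}\label{s.deep}

The copies of $\cX$ in theorem~\ref{t.self} are all the same. By letting the orbit carry the number of its level, we can
make them behave as an arbitrary computable sequence of circuits.

A passage through a circuit is \emph{safe} if all its points are in $[-\frac52,\frac52]^2$, with $|x|\leq\frac14$ before
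each gate $J^{\pm1}$. A \emph{trap} is a merge whose output is led back to its input $+$ through the homothety
$\frac12\id$. An orbit which enters safely by the input $-$ stays in the trap forever, even after a small perturbation.
A \emph{backward trap} is the reversed circuit.

\begin{propo}\label{p.deep}
Let $(\cP_j)_{j\geq1}$ be circuits without directed cycles, computable from $(n,j)$. Assume that each one has upper and
lower inputs and outputs, an output called \emph{sink} and an input called \emph{source}. Then there is a circuit $\cX$,
whose list of nodes does not depend on $n$, and for each $n$ there are an increasing sequence $m(j)\geq2^j$ and strings
$u_m$, with the following property.

Let $\chi_m(x,y)=(x,[u_m]+\Lambda^{-|u_m|}y)$. Use the chart $\chi_m$ at the lower ends of $\cX$ and the chart
$\chi_{m+1}$ at its upper ends. If $m=m(j)$, then $\cX$ performs every safe passage through $\cP_j$; the sink leads to a
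trap and the source comes from a backward trap. For the other values of $m$, it maps the lower input to the upper
output, and the upper input to the lower output, by the identity of $[-1,1]^2$.

These passages through $\cX$ are safe. Their lengths and $|u_m|$ are bounded by a polynomial in $\log(m+2)$.
\end{propo}
\begin{proof}
Fix an algorithm which prints $\cP_1,\cP_2,\dots$ If it completes $\cP_j$ at its step $s_j\geq j$, we set
$m(j)=2^{s_j}$. The circuit to be performed at level $m$ is then computed from $(n,m)$ in a time polynomial in $n$ and
$\log(m+2)$.

The memory of $\cX$ holds an instruction code, the integers $n$ and $m$, and a position in this circuit. It is padded to
a length which only depends on $(n,m)$, and ends with a marker. The point to be processed is read in the chart given by
the memory, as for $\chi_m$. The gates $T,D,A,J$, the forks and the merges only involve $x$, so they act directly on it;
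the side of a fork or a merge is recorded in the instruction code. The gate $\rho$ is obtained by moving the memory to
$x$, rotating, and reversing the memory. The gate $S$ and the vertical shear are obtained by conjugating with a power of
$D$ which depends on the length of the memory. We count each factor $D$ as one position. This also gives $B$.

Six further instruction codes lead to the two traps and to the four distinguished ends. At these ends the memory is a
string $u_m$ or $u_{m+1}$, where $u_m$ encodes $(n,m)$.

The map which sends the memory after one instruction to the memory before the next one is injective. This map and its
inverse are computable in polynomial time. By Bennett's theorem~\cite{Be}, such a map is computed in polynomial time by a
reversible one-tape Turing machine which leaves nothing but the result on its tape.

Such a machine is a circuit, as in~\cite{Mo}. The two halves of the tape are written in binary in $x$ and in $y$, each
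closed by a marker, without trailing blanks. A transition removes a bounded number of bits by forks and adds a bounded
number by merges; reversibility ensures that distinct transitions can be given distinct inputs of the merges. Nothing is
read beyond the markers, so the point stored there is unchanged. The circuit $\cX$ alternates between this machine and
the instruction that it selects.
\end{proof}

\begin{lema}\label{l.dense}
Any smooth orientation-preserving embedding of a rectangle of $[-2,2]^2$ into $[-2,2]^2$ is a $C^3$-limit of words in the
gates which are safe on this rectangle.
\end{lema}
\begin{proof}
Consider the polynomial fields whose flow can be approximated, on the compact sets where it is defined, by compositions
of elements of $G$ and of the maps $J^{\pm1}$, restricted to $\{\pm x<1\}$. By the Lie--Trotter formulas for sums and
brackets, they form a Lie algebra. It contains the constant fields, $\mathfrak{sl}_2$, $x^2\partial_y$ and
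$x^2\partial_x$. By the computation in the proof of proposition~\ref{p.words}, it contains all the polynomial fields. The
embedding is the time-one map of a non-autonomous vector field, which can be approximated by a polynomial one that is
piecewise constant in time. Hence it is approximated by a word in $T,D,S,B,J$ and their inverses.

To make this word safe, we first apply the homothety of ratio $s=\eta^{j}$, with $j$ large and even. We then apply each
letter at scale $s$, and undo the homothety. For $T$ we use~\eqref{e.transl}, whose partial compositions send $x$ into
the interval of radius $2+(1-\eta)^{-j}|x|$. For $S$ we multiply $x$ by $s^{-1/2}$, as in section~\ref{ss.protect}. For
$J$ we repeat the gate $1/s$ times.
\end{proof}

\section{Absence of periodic points: proof of theorem~\ref{t.main}}\label{s.proof}

We will define a sequence of maps $W_j$ of long vertical strips, all close to the identity. The map $W_0$ is one iterate
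of $g$ near $U$. The map $W_j$ calls $W_{j-1}$ a fixed number of times, in different coordinates which are provided by
the level $m(j)$.

\subsection{Averaging along a strip}

\begin{lema}\label{l.average}
For any $\tau>0$ there are $q\geq2$, a rational $\mu\in(0,\frac1{10})$, and diffeomorphisms
$$\Phi_i(z)=\mu\,\big(\psi_i(z)+(c_i,0)\big),\qquad 1\leq i\leq q,$$
of the plane with the following properties.
\begin{itemize}
\item[--] Each $\psi_i-\id$ is $1$-periodic in $y$, smaller than $\frac1{10}$, and supported in $\{|x|<1\}$.
\item[--] The $\Phi_i$ are $\frac14$-contractions. The strips $\Phi_i(\{|x|\leq4\})$ are disjoint and contained in
$\{|x|<\frac14\}$.
\item[--] $\sum_i\|(D\Phi_i)^{-1}\|\,\|D\Phi_i\|^2\leq\tau$.
\item[--] Any vector field $e$ on $\{|x|\leq\frac12\}$ satisfies $\|\sum_i\Phi_i^*e\|_{C^2}\leq\tau\|e\|_{C^2}$ on this
strip.
\end{itemize}
\end{lema}
\begin{proof}
Let $\chi$ be a twist $(\varrho,\omega)\mapsto(\varrho,\omega+\alpha(\varrho))$, in polar coordinates, which is
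supported in the disc of radius $\frac1{30}$ and equals $-\id$ on a smaller disc $\Delta$. Let $\xi_t$, $t\geq0$, be
radial diffeomorphisms supported in $\Delta$, with $\xi_0=\id$ and $\xi_t=e^{-t}\id$ on $\frac12\Delta$. We extend
$\chi\circ\xi_t$ periodically under $\frac1{10}\ZZ^2$, and consider the mean of the trace of its inverse derivative.

For $t=0$ this mean is $2$, since $\chi$ preserves the area. It tends to $-\infty$ as $t\to\infty$: the trace does not
change outside $\Delta$, is negative on $\Delta$, and equals $-2e^t$ on $\frac12\Delta$. Let $\psi$ be a map of this
family for which the mean vanishes. The mean of $(D\psi)^{-1}$ commutes with $\rho$, so it is a multiple of $\rho$. For
the mirror image $\bar\psi$ of $\psi$, it is the opposite matrix.

Let $\psi^v(z)=\psi(z-v)+v$. If $X$ is an affine field with linear part $L$, then
$$(\psi^v)^*X(z)=D\psi(z-v)^{-1}\big(X(z)+L\,(\psi-\id)(z-v)\big).$$
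The second term has zero mean in $v$, because $\psi$ is odd. So $(\psi^v)^*X+(\bar\psi^v)^*X$ has zero mean in $v$. It is
smooth and periodic in $v$. Hence its sum over a regular grid of $k^2$ values of $v$ is $O(k^{-100}|X|)$, in the
$C^2$-norm on any fixed ball.

Let the $\psi_i$ be these maps $\psi^v$ and $\bar\psi^v$, each taken twice, so that $q=4k^2$. In each of them we only
keep the discs of the support which meet $\{|x|\leq\frac12\}$. Let the $c_i$ be distinct multiples of $10$, bounded by
$10q$, which are opposite for the two copies of a same map. Let $\mu=k^{-10}$.

Assume $\|e\|_{C^2}\leq1$. On a ball of radius $20q$ centered on the vertical axis, the field $\mu^{-1}e(\mu z)$ is the
sum of an affine field of size $O(\mu^{-1})$ and of a field of $C^2$-norm $O(\mu q^2)$. For the affine part, the
translations by $\pm c_i$ cancel. Hence
$$\Big\|\sum_i\Phi_i^*e\Big\|_{C^2}=O(k^{-100}\mu^{-1}+\mu q^3)=O(k^{-4}).$$
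The sum in the third item is $O(\mu q)$. It is now enough to take $k$ large.
\end{proof}

\subsection{The diffeomorphism}

We apply lemma~\ref{l.average} with $\tau$ such that $(1+C_2)\tau\leq\frac14$, where $C_2$ is given by
lemma~\ref{l.comp}. We choose rational numbers
$$3>b_1>a_1>b_2>a_2>\dots>b_q>a_q>2,$$
and denote $Z_i(a)=\Phi_i(\{|x|\leq a\})$. For $a\geq1$ this is a straight vertical strip.

We put the coordinates $(x,y)=(10z_1,\,20\mu^{-j}z_2)$ on the upper ends of $\cP_j$, and the coordinates
$(10z_1,\,20\mu^{-(j-1)}z_2)$ on its lower ends. We ask $\cP_j$ to perform the following passages, on the parts of the
given strips where $|z_2|\leq\frac35$.
\begin{itemize}
\item[(a)] From the upper input to the lower output: $\Phi_1$ on $\{|x|\leq4\}$.
\item[(b)] From the lower input to the lower output: $\Phi_{i+1}\circ\Phi_i^{-1}$ on $Z_i(a_i)$, for $i<q$.
\item[(c)] From the lower input to the upper output: $\Phi_q^{-1}$ on $Z_q(a_q)$.
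\item[(d)] The points of the lower input with $|x|\leq4$ which are outside all the $Z_i(b_i)$ go to the sink.
\item[(e)] The points of the lower output with $1\leq|x|\leq4$ come from the source.
\end{itemize}
More precisely, these passages have to be safe on neighborhoods of these sets, whose size in the coordinates $(x,y)$
does not depend on $j$. There, (a), (b) and (c) have to hold up to an error $\varepsilon_1$ in the $C^3$-norm. The small
constant $\varepsilon_1$ is chosen in lemma~\ref{l.wires}; it only depends on the $\Phi_i$, $a_i$, $b_i$.

Such a circuit exists. At each end, the prescribed sets lie in finitely many disjoint vertical strips. A diffeomorphism
acting on the first coordinate sends these strips into the domains of different leaves of a tree of forks. We use such a
tree at each input, and the reversed construction at each output, including the sink and the source. Each passage then
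has its own pair of leaves, and lemma~\ref{l.dense} provides all the maps.

The sequence can be chosen computable. Indeed, let us replace, once and for all, the finitely many maps in (a), (b), (c)
by close approximations which have the same periodicity and are piecewise polynomial with rational coefficients. Whether
a given circuit meets the requirements is then a semi-algebraic question with rational coefficients. It is decidable by
the Tarski--Seidenberg theorem, so an exhaustive search finds $\cP_j$.

Proposition~\ref{p.deep} gives a circuit $\cX$, and theorem~\ref{t.self} gives $n$ and $\cC$. We add one map: the identity
of $[-3,3]^2$, from the lower output to the lower input. Let $f$ be a diffeomorphism of $\DD$ which extends this system,
and let $g$ be $\varepsilon$-close to $f$ in the $C^r$-norm.

We set $m(0)=-1$. For $j\geq0$, let $\Sigma_j^\downarrow$ and $\Sigma_j^\uparrow$ be the lower output and the lower input
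of the copy of $\cX$ at level $m(j)+1$. They are pairwise disjoint subsets of $\DD$. We read them in the chart
$\chi_{m(j)+1}$, with the coordinates $(10z_1,20\mu^{-j}z_2)$. \emph{The set $U$ is the open unit ball of
$\Sigma_0^\downarrow$.} It does not depend on $g$.

We call \emph{stage $j$} the levels $m$ such that $m(j-1)<m\leq m(j)$. Its upper input and output are
$\Sigma^\downarrow_j$ and $\Sigma_j^\uparrow$. Its lower input and output are $\Sigma^\uparrow_{j-1}$ and
$\Sigma_{j-1}^\downarrow$.

A composition of $k$ gates multiplies the size of a small perturbation by at most $e^{O(k)}$. By
proposition~\ref{p.deep}, a passage at level $m$ is thus still defined for $g$, and its $C^2$-error in the charts is at
most $\varepsilon\,2^{-m}e^{o(m)}$. Since $m(j)\geq2^j$, the quantities
$$\mu^{-j}\sum_{m>m(j-1)}2^{-m}e^{o(m)}$$
are bounded. Consequently, if $\varepsilon$ is small, \emph{every stage of $g$ satisfies (a)--(e), up to an error
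$2\varepsilon_1$ in the $C^2$-norm in (a), (b), (c).}

\subsection{The orbits through $U$}

Let $W_0\colon\Sigma_0^\downarrow\to\Sigma_0^\uparrow$ be the restriction of $g$. We define
$W_j\colon\Sigma_j^\downarrow\to\Sigma_j^\uparrow$ by induction. It is the composition of the $q+1$ passages (a), (b),
(c) of the stage $j$, in this order, with $W_{j-1}$ inserted between any two consecutive ones. It is an iterate of $g$.
Let $R_0=10$ and $R_j=\mu^{-1}R_{j-1}-2$.

\begin{lema}\label{l.wires}
For any small $\varepsilon_2>0$, if $\varepsilon_1$ and $\varepsilon$ are small enough, then each $W_j$ is defined on
$\{|x|\leq2,\;|y|\leq R_j\}$. It is $O(\varepsilon_2)$-close to the identity there, uniformly in $j$. On the part where
$|x|\leq\frac12$ it satisfies $\|W_j-\id\|_{C^2}\leq\varepsilon_2$.
\end{lema}
\begin{proof}
This is clear for $j=0$. Assume it for $W_{j-1}=\id+e$. The maps $\Phi_i$ send $\{|x|\leq2,\;|y|\leq R_j\}$ into
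$\{|x|<\frac14,\;|y|\leq R_{j-1}-\mu\}$, and into the interior of $Z_i(a_i)$. So $W_j$ is a perturbation of size
$O(\varepsilon_2)$ of a word which is equal to the identity. We apply lemma~\ref{l.comp} with $r=2$; its constants are
uniform along the strip, by periodicity. On $\{|x|\leq\frac12\}$, lemma~\ref{l.average} gives
$$\|W_j-\id\|_{C^2}\leq\Big\|\sum_i\Phi_i^*e\Big\|_{C^2}+C_2\tau\varepsilon_2+O(\varepsilon_2^2+\varepsilon_1)
\leq\frac{\varepsilon_2}4+O(\varepsilon_2^2+\varepsilon_1)\leq\varepsilon_2.\qedhere$$
\end{proof}

We take $\varepsilon_2$ very small with respect to $\mu$ and to the differences $a_{i-1}-b_i$. We say that a point is
\emph{trapped} if its forward orbit follows the gates into a trap, or if its backward orbit follows them into a backward
trap, at some level.

\begin{lema}\label{l.climb}
Let $p\in\Sigma_{j-1}^\downarrow$ be a point which is not trapped, with $|x|\leq4$ and $|y|\leq R_{j-1}-1$. Then its
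backward orbit follows the gates up to a point of $\Sigma_j^\downarrow$ with $|x|\leq4$ and $|y|\leq R_j-1$. This point
is not trapped.
\end{lema}
\begin{proof}
By (e), the point $p$ satisfies $|x|<1$. So $W_{j-1}(p)$ is defined, and is $O(\varepsilon_2)$-close to $p$. By (d) it
belongs to some strip $Z_i(b_i)$. Hence $z=\Phi_i^{-1}(p)$ satisfies $|x|\leq b_i+O(\varepsilon_2)$.

For each $k<i$ we have $b_i<a_k$, so $\Phi_k(z)$ is inside $Z_k(a_k)$, at a definite distance from its boundary. The
passages (b) and the map $W_{j-1}$ are close to homeomorphisms, so their images cover the expected points. Thus $p$ is the
image by (b) of a point of $\Sigma^\uparrow_{j-1}$ close to $\Phi_{i-1}(z)$, which is the image by $W_{j-1}$ of a nearby
point of $\Sigma_{j-1}^\downarrow$, and so on. We reach a point of $\Sigma_{j-1}^\downarrow$ close to $\Phi_1(z)$. It is
the image by (a) of a point of $\Sigma_j^\downarrow$ which is $O(\varepsilon_2)$-close to $z$. This point satisfies
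$|x|\leq4$ and
$$|y|\leq\mu^{-1}(R_{j-1}-1)+1\leq R_j-1.$$
If it were trapped, $p$ would be trapped too.
\end{proof}

\begin{proof}[\bf Proof of theorem~\ref{t.main}]
Let $p\in U$. If $p$ is trapped, one of its half-orbits eventually avoids $U$. Otherwise, by lemma~\ref{l.climb}, its
backward orbit meets all the sets $\Sigma_j^\downarrow$, which are disjoint. In both cases $p$ is not periodic.

Let $\iota_j$ be the passage (a) of the stage $j$. It is a $\frac12$-contraction from the closed unit ball of
$\Sigma_j^\downarrow$ into the open unit ball of $\Sigma_{j-1}^\downarrow$. So there are points $z_j$ in these balls such
that $\iota_j(z_j)=z_{j-1}$ for all $j$.

Let us follow the orbit of $z_j$ during $W_j$. It goes to $z_{j-1}$, and passes through $z_0$ during the first call of
$W_{j-1}$. The second call starts at a point $z'$ close to $\Phi_2(z_j)$, which is also in the unit ball of
$\Sigma_{j-1}^\downarrow$. Hence $\iota_1\circ\dots\circ\iota_{j-1}(z')$ is a forward iterate of $z_0$, at distance at
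most $2^{2-j}$ from $z_0$. The point $z_0\in U$ is therefore recurrent.
\end{proof}

\begin{proof}[\bf Proof of corollary~\ref{c.all}]
The proof above only uses the restriction of $g$ to the rectangles of the gates. It shows that each point of $U$ has an
infinite half-orbit which stays in these rectangles. So it applies to any injective map which is $C^r$-close to $f$ on
them. If $M$ is a surface, it is enough to embed $\DD$ in $M$ and to extend $f$ by the identity.

If $\dim M\geq3$, we extend $f$ to a two-sphere embedded in a ball of $M$. On a tubular neighborhood we take the product
with a strong normal contraction, and we extend it to a diffeomorphism supported in the ball. The sphere is an
$r$-normally hyperbolic attractor. By~\cite[Theorem 4.1]{HPS}, any $C^r$-close diffeomorphism has an invariant sphere,
$C^r$-close to it, which attracts the tubular neighborhood. The induced map on the sphere is $C^r$-close to $f$. Hence the
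part of the neighborhood which projects on $U$ contains a recurrent point and no periodic point.

For flows we suspend these examples, which are isotopic to the identity in a ball of dimension $\dim M-1$. We embed the
resulting solid torus in $M$ and extend the vector field. The previous arguments apply to the return map of any
$C^r$-close vector field.

In all cases the open set we obtain is $C^k$-open for every $k\geq r$, and contains a smooth system.
\end{proof}

\end{document}
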